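\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\tG{\widetilde G}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
{\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}}
\numberwithin{equation}{section}

\title{On partitions of the disc into congruent Borel sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the closed disc can be partitioned into finitely many, and more than one, pairwise congruent Borel sets. The same holds for the open disc. This settles the planar case of the divisibility problem for balls, and does so with measurable pieces.
\end{abstract}
\maketitle

\section{Introduction}
A subset of Euclidean space is \emph{$m$-divisible} if it is the disjoint union of $m$ pairwise congruent sets. A punctured disc is $m$-divisible for every $m$, since it can be cut into half-open sectors. Putting back the centre destroys this construction. Van der Waerden~\cite{vdW} posed in 1949 the exercise of showing that the disc is not $2$-divisible. This led to the question of whether a disc, or a ball, is $m$-divisible for any finite $m\geq 2$ (see~\cite{Wagon,CFG}).

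Wagon~\cite{Wagon} showed that a ball in $\mathbb R^d$ is not $m$-divisible for $2\leq m\leq d$, and Richter~\cite{Richter} showed that a typical convex body is not divisible at all. In the other direction, Kiss and Laczkovich~\cite{KL} proved that the three-dimensional ball is divisible, and Kiss and Somlai~\cite{KS} did the same for $d=4$ and $d\geq 6$. These proofs use free groups of isometries and the axiom of choice. They do not apply to the plane, whose isometry group is solvable. Related problems, on measurable divisions of spheres and on tilings of the disc in which boundaries may overlap, are studied in~\cite{CGP} and~\cite{KLV}.

In this paper it is shown that the closed disc and the open disc are $m$-divisible with Borel pieces for infinitely many $m$ (Theorem~\ref{main}). The values of $m$ are large and we do not estimate them.

Our pieces fall into a bounded number of orbits under a large group of rotations, except that some of them are reflected in a line about which they are symmetric up to a countable set. In Section~3 we use these reflections to cover the centre exactly once. The argument combines Sierpi\'nski's device of shifting an orbit of an irrational rotation, an identity of discrete Pompeiu type (cf.~\cite{KKS}), and trades like those used by Keevash~\cite{Keevash} for designs. Section~4 turns what remains into a perfect matching problem in a hypergraph of large degree.

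The matching problem is solved by the pattern of nibble, covering down and absorption that is familiar from finite combinatorics~\cite{Rodl,Keevash,GKLO}. Section~5 gives a version of R\"odl's nibble for small discs. In Section~6 we build an absorber, using Borel flows in the manner of Marks and Unger~\cite{MU}. The last section assembles the partition.

\section{Preliminaries}
We identify the plane with $\CC$, write $\sigma$ for complex conjugation, and put $\omega=e^{2\pi i/3}$. Throughout, $n=15p$, where $p\equiv 7\pmod 8$ is a large prime, so that $n\equiv1\pmod 8$. Put $\zeta=e^{2\pi i/p}$. A \emph{constant} is independent of $n$, and $o(1)$ refers to $n\to\infty$.

Let $G$ be the group of $n$th roots of unity and let $\tG=\langle G,\sigma\rangle$. The \emph{mirrors} are the lines $z=g\bar z$ with $g\in G$. The closure of the sector $\Sigma=\{0<\arg z<\pi/n\}$ meets each $\tG$-orbit once. The \emph{pole} of an isometry $h$ is $h^{-1}(0)$; thus $|h(z)|$ is the distance from $z$ to the pole.

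A \emph{sample} is a family $(a+bg)_{g\in G}$ with $a\neq 0$ and $0<|b|\leq 1$.

\begin{Lemma}\label{samples}
The following hold.
\begin{enumerate}
\item If $E\subseteq\mathbb R$ has measure $l$, then $|a+be^{i\theta}|\in E$ for a proportion $O\big(\sqrt{l/\min(|a|,|b|)}\big)$ of the angles $\theta$. The same bound holds for the sample if $l$ is the measure of the $1/n$-neighbourhood of $E$.
\item Unless $b\in G\bar a$, only $O(1)$ points of the sample lie on mirrors.
\item If $|a|$, $|b|$, $c$ are distinct and positive, then only $O(1)$ points of the sample lie on $G\cdot\{|z-c|=\delta\}$.
\item As $g$ runs through the points of $G$ in a fixed arc, $\frac n\pi\arg(a+bg)$ is asymptotically equidistributed modulo $1$, uniformly for $|b|/|a|$ in a compact subset of $(0,1)$.
\end{enumerate}
The constants in (1)--(3) are absolute.
\end{Lemma}
\begin{proof}
For (1), rotate so that $a,b>0$. The derivative of $|a+be^{i\theta}|$ then has absolute value at least $\frac12\min(a,b)|\sin\theta|$.

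Beukers and Smyth~\cite{BS} proved that a Laurent polynomial in $x,y$ whose Newton polygon has area $V>0$ has at most $22V$ zeros in roots of unity, unless it has a factor $x^ky^l-\eta$ with $\eta$ a root of unity. For (2) with $|a|\neq|b|$, apply this to the irreducible polynomial $a+bx-y(\bar a+\bar bx^{-1})$. If $|a|=|b|$, use the identity $(a+bg)/\overline{(a+bg)}=bg/\bar a$. For (3), a binomial factor of $(a+bx-cy)(\bar a+\bar bx^{-1}-cy^{-1})-\delta^2$ would make $|a+bx-cy|$ constant on a coset of a circle subgroup. A Laurent polynomial of constant modulus on the unit circle is a monomial, so two of the three terms would cancel.

Finally, $\arg(a+be^{i\theta})$ has only two inflection points, and (4) follows from van der Corput's second derivative test~\cite{GK}.
\end{proof}

Two remarks will be used for fixed $n$. First, if each member of a compact family of samples has at most $k$ points in a closed set, then the same is true of a small neighbourhood of that set. Similarly, a short enough interval contains the moduli of at most two points of each member.

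Second, call a finite family of discs with a common radius a \emph{bundle}. Consider finitely many bundles with fixed centres, and finitely many samples whose coefficients $b$ are fixed multiples of a parameter $v\in\CC$. For almost every choice of the radii, there is no $v$ for which these samples meet the $\tG$-orbits of the boundaries of three different bundles. Indeed, the three radii would lie in one of finitely many Lipschitz images of the plane. We call such radii \emph{generic}.

For a free Borel action of $\ZZ^d$, join two points if they differ by a vector of sup norm $1$. A \emph{flow} is an antisymmetric function on the edges. Its \emph{divergence} at a point is the sum over the outgoing edges.

\begin{Lemma}\label{flows}
Consider a free Borel action of $\ZZ^d$ with $d\geq 2$.
\begin{enumerate}
\item A Borel flow with integer divergence is within $3^d$ of an integer Borel flow with the same divergence.
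\item Each real Borel function differs from an integer-valued Borel function by the divergence of a Borel flow bounded by $1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) is~\cite[Lemma~5.4]{MU}. By~\cite[Proposition~2.5]{BKS} and~\cite[Proposition~2.3]{BPZ}, the graph has a Borel spanning forest whose components are one-ended. For (2), send along each edge of the forest, towards the end, the fractional part of the sum of the function over the finite set that the edge cuts off.
\end{proof}

We also use the Lov\'asz local lemma and standard tail bounds~\cite{AS}, and Haxell's theorem~\cite{Haxell}: if the vertices of a finite graph of maximum degree $\Delta\geq1$ are partitioned into classes of size at least $2\Delta$, then there is an independent set meeting every class.

\section{Covering the centre}
In this section we solve the problem for a countable set.

\begin{Prop}\label{centre}
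There are constants $q\in\mathbb N$ and $\kappa>0$ such that, for each $n$, there exist a set $R$ of algebraic numbers of modulus $1$ with $R\cap-R=\emptyset$, a set $H_0$ of at most $q$ isometries $h(z)=\alpha z+\beta$, and exponents $\epsilon(g,h)\in\{0,1\}$ with the following properties.
\begin{enumerate}
\item We have $\sigma H_0\sigma=H_0$. For each $h\in H_0$, the number $\alpha$ lies in $q^{-1}G\,\ZZ[\omega]$ and is not a root of unity, and $\beta$ is algebraic with $|\beta|\leq q$.
\item The $2|H_0|$ points $\pm h^{-1}(0)$ are at mutual distance at least $\kappa$.
\item The sets $gh\sigma^{\epsilon(g,h)}(\pm R)$, for $g\in G$, $h\in H_0$ and both signs, are pairwise disjoint. Their union is $G$-invariant and contains $0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\Pi=\{\pm\omega,\pm\bar\omega\}$. A \emph{brick} is a set $k\Pi$, together with the orientation-preserving isometry $k$. Put $\Pi_0=\Pi-\omega$. The points of $\Pi_1=\Pi_0\setminus\{0\}$ have moduli $1,\sqrt3,2$.

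\emph{Step 1: a signed relation.} In the group ring of $(\CC,+)$, put $e_j=[\omega^j]+[-\omega^j]$. The bricks $\omega^j\Pi$ are $e_1+e_2$, $e_2+e_0$ and $e_0+e_1$, so the ideal they generate contains each $2e_j$. Since
\[e_0^2+e_1^2+e_2^2-e_0e_1e_2=4[0],\]
it contains $8[0]$. Fix a generator $w$ of $G$ and let $Z_0=\bigcup_{j=1}^8w^j\Pi_1$. Then $Z_0=\sum_{j=1}^8w^j\Pi_0-8[0]$ is a signed sum of boundedly many bricks.

\emph{Step 2: removing multiplicities.} For a brick $B$ and a variable $u$ on the unit circle, we have
\begin{equation}\label{split}
B=\sum_{b\in B}(b+u\Pi_0)-\sum_{e\in\Pi_1}(B+ue).
\end{equation}
Split each brick of the relation by \eqref{split}, using a new variable each time. Each new point lies in one positive and one negative brick. At each old point $b$, pair off the positive and negative bricks through $b$; one positive brick is left over if $b\in Z_0$. Replace each pair using
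\[(b+u\Pi_0)-(b+u'\Pi_0)=\sum_{e\in\Pi_1}(b+ue+u'\Pi_0)-\sum_{e\in\Pi_1}(b+u'e+u\Pi_0).\]
Finally, split every brick once more by \eqref{split}, again with new variables.

Regard the points as polynomials in the variables. The negative bricks now partition a set $Q$, and the positive bricks partition $Q\sqcup Z_0$. Each point of $Q$ involves a variable, with coefficient in $\Pi_1$. Hence the sets $gQ$, $g\in G$, are disjoint from each other and from $G\Pi_0$.

Let $\mathcal K$ consist of the isometries of these bricks and the map $k_0(z)=z-\omega$. Declare $k_0$ to be \emph{on} at $g=1$ only. Declare the positive bricks to be on at $g=w^{8l}$ for $0\leq l<(n-1)/8$, and the negative bricks to be on at all other $g$. Then the sets $gk\Pi$ with $k$ on at $g$ partition $G\Pi_0\cup GQ$. Enlarge $\mathcal K$ by the maps $\sigma k\sigma$, which are never on.

In the last splitting, let $B=k\Pi$ have pole $t$ and linear part $\alpha$. Its offspring have poles $t-\bar\alpha eu$ and $\omega-b/u$. Each vertex $b$ of $B$ has sup norm at least $1$ as a function of the variables, and these vertices have the same moduli as $t\pm\omega$ and $t\pm\bar\omega$. Comparing coefficients shows that any two of the points $\pm k^{-1}(0)$, $k\in\mathcal K$, differ by a Laurent polynomial of sup norm at least $1/4$.

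\emph{Step 3: choosing the variables.} Introduce one more variable $\xi$, and let $H_0$ consist of the maps $z\mapsto k(\xi^{\pm1}z)$ with $k\in\mathcal K$. To each variable in turn, with $\xi$ last, assign a finite set of positive powers of $\varpi/\bar\varpi$. Here $\varpi$ is a split prime of $\ZZ[\omega]$ that is very large in terms of the earlier choices. Take these sets to be nearly equidistributed on the circle. They are independent of $n$. By compactness, for each $n$ some choice of values from them gives (2).

If $\varpi/\bar\varpi$ is a root of a nonzero polynomial over the algebraic integers, then $\bar\varpi$ divides the leading coefficient, and so some conjugate of that coefficient has modulus at least $|\varpi|$. Therefore our values satisfy no nontrivial Laurent relation that has boundedly many terms with coefficients in $\pm G$ and bounded degree in the variables other than $\xi$. In particular, the partition of Step~2 survives, and (1) holds.

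\emph{Step 4: turning bricks on.} Put $R=\{\omega\xi^{2j+1}\mid j\geq0\}$ and
\[T=\{\pm\omega\xi^{2j},\ \pm\bar\omega\xi^{-2j}\mid j\geq1\}.\]
The four sets $\pm\xi R$, $\pm\bar\xi\,\sigma R$ partition $T$. The four sets $\pm\bar\xi R$, $\pm\xi\,\sigma R$ partition $T\sqcup\Pi$. Choose the exponents to give the second arrangement when $k$ is on at $g$, and the first otherwise.

By Step~3, a point of $gkT$ can lie in $g'k'(T\cup\Pi)$ only if $gk(z)=g'k'(\pm z)$ identically. The poles then force $k=k'$ and $g=g'$. This gives (3).
\end{proof}

\section{Tiles and switches}
Put $c=10^{-6}/q$, and let $C_0$ be a large absolute constant. Let $\delta_0>0$ be a small constant, which will be the last one chosen before $n$.

For $1\leq j\leq C_0q$, choose small angles $\theta_j>0$ such that the numbers $1-\cos\theta_j$ and $3(1-\cos\theta_j)$ are all distinct. Choose $g_j\in G$ with $g_j=e^{i\theta_j}+o(1)$, and a much smaller transcendental constant $\delta>0$. Let $H$ consist of the maps $z\mapsto\delta h(z/\delta)$ with $h\in H_0$, and the translations by $2c(g_j-1)$ and $2c(\bar g_j-1)$. We arrange that all their poles have modulus less than $\delta_0-\delta$.

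List the maps $z\mapsto h(\pm z)$, $h\in H$, as $\phi_1,\dots,\phi_r$, with linear parts $\alpha_i$. Call $i$ \emph{plain} if $h$ is one of the translations. The number $r_1$ of plain indices satisfies
\begin{equation}\label{dominant}
r_1\geq C_0(r+1-r_1).
\end{equation}
Put $\phi_0(z)=c+z$ and $\phi_*(z)=c-z$. The poles $t_i$ of these $r+2$ maps are separated by a positive constant. For $i\neq j$ we write $S_{ij}(v)$ for the sample $(\phi_j\phi_i^{-1}(gv))_{g\in G}$. It has $|a|=|t_i-t_j|$ and $|b|=|v|$.

Let $\Gamma=G\cdot\{|z-c|=\delta\}$, and put $s_i=\bar\alpha_i\overline{\phi_i(-c)}$ for $1\leq i\leq r$. By Lemma~\ref{samples}(2), the sample $S_{0i}(v)$ has $O(1)$ points on mirrors unless $v\in Gs_i$. The same holds for $S_{0*}(v)$ unless $v\in-2cG$.

\begin{Lemma}\label{general}
The $g_j$ can be chosen so that the $2r$ points $\phi_i(-c)$, $\phi_i(-3c)$, $1\leq i\leq r$, lie in distinct $G$-orbits and have moduli different from $c$, and so that neither they nor the $s_i$ lie on a mirror or on $\Gamma$.
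\end{Lemma}
\begin{proof}
For plain $i$, the points are $c(2g-k)$ with $k\in\{3,1,5,-1\}$ and $g\in\{g_j,\bar g_j\}$, and $s_i=\pm\overline{\phi_i(-c)}$. They are algebraic, and their moduli are distinct except for conjugate pairs. Lemma~\ref{samples}(2) lets us keep them off the mirrors. For the other indices, the points are $-\alpha_i(c+\delta t)$ and $-\alpha_i(3c+\delta t)$, with distinct nonzero algebraic numbers $t$. Since $\alpha_i$ is not a root of unity, the assertions follow by comparing coefficients of $\delta$.
\end{proof}

Put $\epsilon(g,h)=0$ for the translations. The sets $g\phi_0(\delta R)$ and $gh\sigma^{\epsilon(g,h)}(\pm\delta R)$, $h\in H$, are pairwise disjoint, by Proposition~\ref{centre} and the transcendence of $\delta$. Let $Z$ be their union. It is $G$-invariant, contains $0$, and lies in $\{|z|<\delta_0\}\cup\Gamma$.

\begin{Def}
A \emph{packing} is a Borel set $A$ such that $A\cup-A$ is $\sigma$-invariant and the map $(g,i,x)\mapsto g\phi_i(x)$ is injective on $G\times\{0,\dots,r\}\times A$. We say that $A$ \emph{covers} the points in the image of this map.
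\end{Def}

\begin{Lemma}\label{reduction}
Suppose that $D\supseteq Z$ and that a packing $A$ covers exactly $D\setminus Z$. Then $D$ is partitioned into $n(r+1)$ congruent Borel sets.
\end{Lemma}
\begin{proof}
Put $A'=A\cup\delta R$, and take the sets $g\phi_0(A')$ and $gh\sigma^{\epsilon(g,h)}(\pm A')$. The sets $\pm\sigma A$ partition the same set as $\pm A$. Thus the copies of $A$ partition $D\setminus Z$, while the copies of $\delta R$ partition $Z$.
\end{proof}

To \emph{use the tile $x$} is to put one of $\pm x$ and one of $\pm\bar x$ into $A$. Since $\sigma H\sigma=H$, this covers the $\tG$-orbits of the \emph{core points} $\phi_1(x),\dots,\phi_r(x)$, whatever the signs. It also covers the $G$-orbits of one of $c\pm x$ and of one of $c\pm\bar x$, and these two choices are independent. Call $x$ \emph{regular} if the $r+2$ points $\phi_i(x)$ have distinct moduli and lie off the mirrors.

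For $g\in G$, the tile $\bar gu-c$ can cover either $u$ or $2cg-u$. Its points have moduli $|u-g(c+t_i)|$. We call the map $u\mapsto2cg-u$ the \emph{switch with letter $g$}. Translation by $2c(g-g')$ is a product of two switches. The cube roots and the fifth roots of unity each sum to zero, so $1$ is a sum of six differences of elements of $G$. Hence translation by $2cg$ is a product of twelve switches. In particular, for plain $i$ a fixed word of at most $15$ switches takes $\phi_i(x)$ to $x$.

\section{Fractional packings}
For a continuous function $w$ on $\CC$, define
\[Lw(v)=\frac1n\sum_{i=0}^r\sum_{g\in G}w(\phi_i^{-1}(gv)).\]
If $w$ is $\sigma$-invariant, then $Lw$ is $\tG$-invariant. We first show that $L$ has a right inverse on the annulus $J=\{1/5\leq|z|\leq4/5\}$. All norms are sup norms.

\begin{Lemma}\label{inverse}
There is a linear map $Q$ from the continuous $\tG$-invariant functions supported in $J$ to the continuous $\sigma$-invariant functions supported in $\bigcap_{i=0}^r\phi_i^{-1}(J)$ such that $LQf=f$. Its norm is bounded independently of $n$ and $\delta_0$.
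\end{Lemma}
\begin{proof}
Write $\langle f\rangle$ for the $G$-average of $f$. If $w(x)=f(g(c+x))-f(g(c-x))$, then the core terms cancel and
\[Lw=\langle f\rangle-\langle f(2cg-\cdot)\rangle.\]
So, modulo the image of $L$, we may move a function by a switch.

Cut $f$ by a partition of unity into $N_0$ pieces whose supports have diameter at most $1/100$, where $N_0$ is an absolute constant. Move each piece into $\{0.45<|z|<0.55\}$ by $O(1/c)$ switches, with letters pointing towards or away from the piece. The moduli of the points of these tiles move towards $1/2$, so they stay in $J$. Let $f_1$ be the sum of the moved pieces, so that $\|f_1\|\leq N_0\|f\|$.

Now subtract $L(f_1/r_1)$. Each of its $r_1$ plain terms can be moved by switches to $\langle f_1\rangle/r_1$. The other terms are supported in $J$, and by \eqref{dominant} their sum has norm at most $N_0\|f\|/C_0\leq\|f\|/2$. Iterate, sum the series, and average over $\sigma$.
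\end{proof}

Next we turn a fractional packing into a packing.

\begin{Prop}\label{nibble}
Fix positive constants $\varrho$, $M$ and $\varepsilon$, and let $n$ be large. Let $w$ be continuous and $\sigma$-invariant, with $0\leq w\leq M$ and $Lw\leq1$. Suppose that every $x$ in its support is regular and has $\varrho\leq|\phi_i(x)|\leq1$ for $0\leq i\leq r$. Then any neighbourhood of the support contains an open $\sigma$-invariant packing that covers at least
\[\sum_{u\in S_{i0}(v)}Lw(u)-\varepsilon n\]
points of $S_{i0}(v)$, whenever $\varrho\leq|v|\leq1$ and $i\in\{*,1,\dots,r\}$.
\end{Prop}
\begin{proof}
Put $\theta=n^{-1/10}$ and $y_k=(1-\theta)^k$. We carry out rounds until $y_k<\varepsilon/2$; there are $O(1/\theta)$ of them. In each round we delete the $\tG$-orbits of finitely many bundles of tiny discs. Let $V_k$ be what is left after $k$ rounds.

For $\varrho\leq|v|\leq1$ and $x_g=\phi_i^{-1}(gv)$, consider the \emph{tests}
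\begin{align*}
T_k(v,i)&=\frac1n\sum_gw(x_g)\prod_{0\leq j\leq r,\ j\neq i}1_{V_k}(\phi_jx_g)&&(0\leq i\leq r),\\
U_k(v,i)&=\frac1n\sum_gLw(\phi_0x_g)\,1_{V_k}(\phi_0x_g)&&(i\neq0).
\end{align*}
Each term of a test involves a tuple of at most $r$ points. We maintain
\[|T_k-y_k^rT_0|\leq e_k,\qquad|U_k-y_kU_0|\leq e_k,\]
where $e_0=0$ and $e_{k+1}=(1+O(\theta))e_k+o(\theta)$. Thus $e_k=o(1)$ throughout.

For the next round choose $s>0$ very small in terms of $n$, $w$ and the earlier rounds. The earlier radii will be generic. So in each test only $O(1)$ tuples come within $10s$ of the boundary of $V_k$, and we can ignore these. Also, a bundle of at most $r+1$ discs of radius $2s$ meets, modulo $\tG$, only $O(1)$ tuples of a test.

Select bundles independently as follows. For each $x\in\frac sn\ZZ[i]$ in the upper half-plane, select the bundle of discs of radius $s$ about $\phi_0(x),\dots,\phi_r(x)$ with probability $\theta w(x)y_k^{-r}/(\pi n^3)$, provided that the doubled discs lie in $V_k$. For each $u\in\frac sn\ZZ[i]\cap\Sigma$ with $|u|\leq2$, select the single disc of radius $s$ about $u$ with probability $\theta(1-Lw(u))/(\pi n^2)$. Discard all selected bundles whose doubled discs overlap, modulo $\tG$, those of another selected bundle. Delete the orbits of the rest. For each surviving bundle of the first kind, add the disc about $x$ and its conjugate to the packing.

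Let $u\in V_k$ be a point of a tuple of nonzero weight. The bundles of the first kind through $\tG u$ have total probability
\[\theta y_k^{-r}\sum_iT_k(u,i)+o(\theta)=\theta Lw(u)+O(\theta e_k)+o(\theta).\]
Those of both kinds have total probability $\theta+O(\theta e_k)+o(\theta)$. The bundles through two given points of one tuple have total probability $O(\theta/n)$.

First count the effect of each selected bundle on a test as if no other were selected. After multiplying by $n$, this is a sum of independent bounded variables with mean $O(\theta n)$. By Bernstein's inequality it is within $n^{2/3}$ of its mean, except with probability $n^{-\infty}$, that is, smaller than any power of $1/n$.

To bound the error in this count, call two bundles \emph{related} if they overlap as above or meet the same tuple. The bundles related to a given one have total probability $O(\theta)$. So the expected number $\mu$ of related selected pairs that meet the test is $O(\theta^2n)$. The probability of $l$ disjoint such pairs is at most $\mu^l/l!$. Except with probability $n^{-\infty}$, there are thus $O(\theta^2n)$ disjoint pairs, and none of the bundles concerned is related to more than $\log n$ selected ones. The error is then $O(\theta^2n\log n)=o(\theta n)$.

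Hence, except with probability $n^{-\infty}$, the test obeys the required bound. In the same way, the proportion of $S_{i0}(v)$ that is newly covered is at least $\theta U_k(v,i)-o(\theta)$.

These estimates also hold with the radii $s(1\pm3/n)$. It therefore suffices to impose them for $v$ in a grid of mesh $s/n$. Each of the resulting bad events depends on $n^{O(1)}$ others, so the local lemma gives a selection that avoids them all. We then perturb the radii within $[s,s(1+1/n)]$ to make them generic. Summing $\theta y_kU_0$ over the rounds finishes the proof.
\end{proof}

\section{Absorbers}
Put
\[\lambda=2c(\zeta-1),\qquad\Lambda=\lambda\ZZ[\omega],\qquad\tau=\lambda(\zeta^{-1}+2\zeta).\]
Let $E_\ell$ be the set of points that can be reached by at most $\ell$ switches from the mirrors or from $Z\cup\sigma Z$. Our packings will be $\sigma$-symmetric outside $E_\ell$, so we first show that this set is sparse. Recall that any $p-1$ distinct powers of $\zeta$ are linearly independent over $\QQ(e^{2\pi i/15})$.

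\begin{Lemma}\label{sparse}
For every $z$, the number of integers $j$ such that $z+j\tau+\Lambda$ meets $E_\ell$ is bounded in terms of $\ell$.
\end{Lemma}
\begin{proof}
A sum involving boundedly many powers of $\zeta$ has well-defined coefficients over $\QQ(e^{2\pi i/15})$, with exponents in $\ZZ/p\ZZ$. Call a number \emph{short} if it is $c$ times a sum of $O_\ell(1)$ elements of $\pm G$. An element $\nu\in j\tau+\Lambda$ has exponents in $[-1,2]$, and its end coefficients are $-2cj$ and $4cj$. So if $\nu$ is short, or if $\nu-e\bar\nu$ is short for some $e\in G$, then $j=O_\ell(1)$.

The points reached from $Z\cup\sigma Z$ have the form $\delta y+\mu$, with $y$ algebraic and $\mu$ short. If two of them have an algebraic difference, then that difference is short. They therefore account for boundedly many $j$.

Each point $z_k$ reached from a mirror satisfies $z_k-e_k\bar z_k=\mu_k$, with $e_k\in G$ and $\mu_k$ short. Suppose that such points occur for very many values $j_k$. We may assume that these values are far apart. Then the $e_k$ are distinct, so at most $15$ of them have any given exponent $a_k$. Choose three of them such that $a_1$ and $a_3$ are at distance more than $4$ from $0$, and $a_2$ is at distance more than $4$ from $a_1$, $a_3$ and $a_1+a_3$.

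Put $\nu_k=z_k-z_3$. Eliminating $z_3$ from the three equations shows that
\[(e_2-e_3)(\nu_1-e_1\bar\nu_1)+(e_3-e_1)(\nu_2-e_2\bar\nu_2)\]
is short. Only the term $e_2\nu_1$ contributes to the exponent $a_2+2$. Hence $j_1-j_3$ is bounded, which is a contradiction.
\end{proof}

By a \emph{ring} we mean a finite union of open annuli centred at $0$. We identify it with its set of radii, whose measure is its \emph{width}. Given a ring $P\subseteq(1/3,2/3)$ and a constant $N$, cut $P\cap\Sigma$ along circles into \emph{cells} of radial length between $N/n$ and $2N/n$. A \emph{fibre} is the intersection of a cell with a coset of $\Lambda$.

\begin{Def}
A $G$-invariant Borel set $Y\subseteq P$ is \emph{admissible} if it misses the mirrors, $Y\mathbin\triangle\sigma Y\subseteq E_\ell$, and each fibre has at most one point outside $Y\cap\sigma Y$.
\end{Def}

\begin{Prop}\label{absorber}
Given $\ell$ and $\varepsilon_1>0$, there are constants $N$ and $\varepsilon_2>0$, independent of $\delta_0$, with the following property. Let $P\subseteq(1/3,2/3)$ be a ring, and let $\Omega\supseteq P$ be a ring of width at most $\varepsilon_2$. For large $n$ there is a $\tG$-invariant finite union $W\subseteq\{0.3<|z|<0.7\}$ of open discs, disjoint from $\overline\Omega$ and from the mirrors, such that:
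\begin{enumerate}
\item for every admissible $Y$, some packing covers exactly $W\cup Y$;
\item each sample $S_{ij}(v)$ has at most $\varepsilon_1n$ points in $\overline W$, and $o(n)$ points in $\partial W$.
\end{enumerate}
\end{Prop}
\begin{proof}
\emph{Step 1: a tiling up to switches.} Fix a cell $B$ and put $\mathbb T=\CC/\Lambda$. Let $T$ be a half-open fundamental rhombus of $q\Lambda$ that meets $B$.

For $0\leq i\leq r$ we choose an isometry $\psi_i$ taking $T$ to within $O(1/n)$ of $B$. If $i$ is plain, let $\psi_i$ be the identity. Otherwise let $\psi_i=g\phi_i+2c(g'+g'')$, with $g,g',g''\in G$. Here $g$ is chosen so that the linear part is $1+O(1/n)$ and lies in $\langle\zeta\rangle q^{-1}\ZZ[\omega]$, with $g=1$ for $i=0$. Suitable $g',g''$ exist because $2c(G+G)$ is $O(1/n)$-dense in the disc of radius $4c$. For a function $f$ on $T$, let $\psi_{i*}f$ be its push-forward to $\mathbb T$, obtained by summing over preimages.

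Let $Y$ be admissible, put $Y_0=Y\cap\sigma Y\cap B$, and let $y\colon\mathbb T\to\ZZ$ count the points of $Y_0$ in each fibre. The sides of $B$ are much longer than $|\lambda|$, so $K\leq y\leq2K$ for some $K\geq N$.

Consider the equation $\sum_i\psi_{i*}f=y$ for a $\Lambda$-periodic function $f$ on $T$. The plain terms give $r_1q^2f$, and each other term has norm at most $20q^2\|f\|$. By \eqref{dominant}, a Neumann series gives a Borel solution with $f\geq K/(2r_1q^2)$.

Translation by $q\lambda\zeta$ and $q\lambda\omega\zeta$ defines a free action of $\ZZ^2$ on $\CC/q\Lambda$, which we identify with $T$. Round $f$ to an integer-valued function $m$ by Lemma~\ref{flows}(2). Each $\psi_i$ takes an edge of this action to a path of bounded length for the translations of $\mathbb T$ by $\lambda\zeta^a$ and $\lambda\omega\zeta^a$, where $a$ runs over at most $2r+4$ nonzero exponents. These translations generate a free action of some $\ZZ^d$. Thus $\sum_i\psi_{i*}m-y$ is the divergence of a Borel flow that is bounded in terms of $q$. By Lemma~\ref{flows}(1) we may take the flow to be integral.

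Call a triple $(x,k,i)$ with $x\in T$, $1\leq k\leq m(x)$ and $0\leq i\leq r$ a \emph{demand}, and locate it at $\psi_i(x)\in\mathbb T$. If $N$ is large, each location has more demands than the flow takes out of it. So the flow gives a Borel bijection from the demands onto $Y_0$ that moves each location by at most one edge. Let $Y_1\subseteq Y_0$ be the image of the demands with $i=0$. Since $\psi_0$ is a translation, $Y_1$ has as many points in each fibre as we like, once $N$ is large.

By admissibility and Lemma~\ref{sparse}, the set $Y'=(Y\cap B)\setminus Y_0$ has boundedly many points over each $\tau$-orbit in $\mathbb T$. Send from each $t\in\mathbb T$ to $t+\tau$ as many points as $Y'$ has over $\{t,t-\tau,t-2\tau,\dots\}$. This gives a Borel bijection $Y_1\cup Y'\to Y_1$. We do the same for $\sigma Y$.

We obtain Borel bijections $\beta$ and $\beta'$ from the demands onto $Y\cap B$ and $\sigma Y\cap B$, which agree when $i\neq0$. Put $\psi_*=\psi_0$ and write
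\[\beta(x,k,i)=\psi_i(x)+\nu_i,\qquad\beta'(x,k,0)=\psi_*(x)+\nu_*.\]
Each $\nu_i$ is a sum of boundedly many elements of $\pm\lambda G$. The tuple $(\nu_i)$ is the \emph{type} of $(x,k)$. It belongs to a list of bounded length that does not depend on $Y$. For given $x$, different values of $k$ have different types.

\emph{Step 2: realizing one type.} Fix a type, choose $\gamma_0\in G$, and put $x'=x+2cq\gamma_0$. Recall that $q\alpha_i\in G\,\ZZ[\omega]$. So for each $i\in\{*,0,\dots,r\}$ there is a nonempty word of switches, of bounded length and independent of $x$, that leads from a point of $G\phi_i(x')$ to $\psi_i(x)+\nu_i$. By the choice of $c$, the moduli along the way stay within $1/100$ of $|x|$.

Insert a pair of new letters at both ends of this word and between any two of its letters. A pair acts as a translation. So we can restore the endpoint by appending, for each pair in turn, the same two letters in a suitable order. The resulting path $u_0,\dots,u_l$ is the $i$th \emph{link}. Its \emph{footprint} consists of $u_0,\dots,u_{l-1}$ and the core points of its $l$ tiles.

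Suppose that the footprint points of all $r+2$ links have distinct moduli and lie off the mirrors. If each switch covers its initial point and the conjugate of that point, then the links cover exactly the $\tG$-orbits of the footprints. This is the \emph{idle} state.

In the \emph{active} state we add $x'$ and $-\overline{x'}$ to the packing. In links $1,\dots,r$, each switch now covers its final point and the conjugate. In link $0$ we make this change only for the points themselves, and in link $*$ only for their conjugates. The active state covers the same set as the idle state, together with the $G$-orbits of the points $\psi_i(x)+\nu_i$ with $i\neq*$, and of the conjugates of those with $i\neq0$.

\emph{Step 3: placing the links.} Let $k_0$ bound the number of footprint points for one type, and put $\eta=1/(100k_0)$. For each cell, cover $T$ by $O(1)$ discs of radius $\eta/n$. We treat the triples consisting of a cell, one of these discs and a type one at a time. There are $O(\varepsilon_2n)$ triples.

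For each triple, choose $\gamma_0$ and all the new letters independently and uniformly from $G\cap I$. Here $I$ is an arc about $1$, so short that the pairs move the links by $O(c)$ in total. Let $x$ be the centre of the disc, and let $K_1$ be a large constant depending on $\varepsilon_1$. We require that each footprint point be at distance more than $2\eta/n$ from the mirrors. We also require that its modulus be at distance more than $K_1/n$ from $\Omega$, and from the moduli of all other footprint points chosen so far.

Up to a fixed rotation and a rotation in $G$, each footprint point has the form $a+b\gamma$ in one of the random letters $\gamma$, with $c/2\leq|b|\leq2cq$ and $|a|\geq0.3$. By Lemma~\ref{samples}(4), the condition on mirrors fails with probability at most $6\eta k_0+o(1)$. By Lemma~\ref{samples}(1), the conditions on $\Omega$ and on earlier triples fail with probability $O(\sqrt{K_1\varepsilon_2})$, which is small if $\varepsilon_2$ is.

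It remains to compare two footprint points of the present triple. We claim that the difference of their squared moduli, as a trigonometric polynomial in the random letters, has a coefficient bounded away from zero. It is then $O(K_1/n)$ only with probability $o(1)$.

For the initial points of two links, use $\gamma_0$ and the separation of the poles. Otherwise fix $\gamma_0$. A footprint point of a link has modulus $|a+\sum b_\gamma\gamma|$, where the sum is over the new letters of that link and $|a|$ is within $1/50$ of $|x|$. The coefficient of $\gamma$ in the squared modulus is $\bar ab_\gamma$. The number $|b_\gamma|$ equals $2c$ between the two occurrences of $\gamma$. It is within $\delta_0$ of $c$ at the core points of these two occurrences, and it is $0$ elsewhere. This pattern of sizes distinguishes any two of our points, unless they belong to one tile. In that case either $a$ or a single $b_\gamma$ differs by the distance between two poles, and the other coefficients agree and are not all zero. The claim follows, so the letters can be chosen.

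Enlarge the covering discs to generic radii between $\eta/n$ and $2\eta/n$. Each footprint point is an isometric image of $x$. So as $x$ runs over a disc, the footprints sweep out a bundle of discs. Let $W$ be the union of the $\tG$-orbits of all these bundles.

Given $Y$, activate for each $(x,k)$ the links of its type, in the first covering disc that contains $x$. Leave all other links idle. This proves (1).

The moduli of $W$ lie in intervals of length at most $4\eta/n$ whose centres are $K_1/n$ apart. Along a sample that meets $W$, consecutive moduli differ by at most $7/n$, and this difference varies slowly away from the two extrema. So the proportion of the sample in $\overline W$ is at most $20/K_1+o(1)$. The bound for $\partial W$ follows from the genericity of the radii and Lemma~\ref{samples}(1).
\end{proof}

\section{Divisibility of the disc}
The last tool covers a sparse set at the expense of a ring. For $v\in\CC$ and $g\in G$, call the points $\phi_i(gv-c)$, $i\in\{*,1,\dots,r\}$, the \emph{targets} of $(v,g)$.

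\begin{Lemma}\label{cover}
For each $\kappa_1>0$ there is $\varepsilon>0$, independent of $\delta_0$, with the following property. Let $Y\not\ni0$ be a compact $\tG$-invariant set and let $P$ be a ring. Suppose that a relatively open set of \emph{good} pairs in $Y\times G$ is given, with at least $\kappa_1n$ pairs for each $v\in Y$. Suppose that the targets of a good pair lie in $P$, off the mirrors, and have distinct moduli. Suppose also that $S_{i0}(z)$ has at most $\varepsilon n$ points in $Y$ whenever $z\in\overline P$ and $i\neq0$.

Let $Y'\subseteq Y$ be a $G$-invariant Borel set that misses the $\tG$-orbits of these targets. Then some packing covers $Y'$ and otherwise only points in those orbits. If it covers just one of $z,\bar z\in P\setminus Y'$, then $z$ is reached by one switch from a mirror or from $Y'\mathbin\triangle\sigma Y'$.

If $P\subseteq(1/3,2/3)$ and $\varepsilon$ may depend on $N$ and $\kappa_1$, we can also arrange, for large $n$, that each fibre contains at most one point of the orbits of the targets used.
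\end{Lemma}
\begin{proof}
Cut $Y\cap\overline\Sigma$ into pieces by a square grid of very small mesh $s$. By compactness, each piece has at least $\kappa_1n$ letters that are good on all of it, and its $r+1$ target sets are then disjoint modulo $\tG$.

Join two pairs consisting of a piece and such a letter if their target sets meet modulo $\tG$. Fix a pair, and a point $z$ in one of its target sets. If a pair $(Y_1,g)$ is joined to it through that set, then $gY_1$ is within $O(s)$ of a point of some $S_{i0}(z)$ or $S_{i0}(\bar z)$. At most $2(r+1)\varepsilon n$ of these points are that close to $Y$, and each is close to $O(1)$ of the sets $gY_1$. So the degrees are $O(r^2\varepsilon n)$, and Haxell's theorem gives a letter for each piece with all target sets disjoint.

For $v$ in a piece with letter $g$, put $x=gv-c$. If $v$ is off the mirrors and both $v$ and $\bar v$ lie in $Y'$, add $x$ and $\bar x$ to the packing. If $v\in Y'$ is on a mirror, or if only $v$ lies in $Y'$, add $x$ and $-\bar x$. If only $\bar v$ lies in $Y'$, add $-x$ and $\bar x$.

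For the last assertion, discard the $o(n)$ letters for which two targets have moduli within $10N/n$. Also join two pairs if the orbits of their target sets meet a common fibre. This multiplies the degrees by a constant depending on $N$.
\end{proof}

We can now prove our main result.

\begin{Thm}\label{main}
Let $D$ be the closed or the open unit disc. For infinitely many integers $m$, the set $D$ is the disjoint union of $m$ pairwise congruent Borel sets.
\end{Thm}
\begin{proof}
By Lemma~\ref{reduction}, it suffices to find, for all large $n$, a packing that covers exactly $D\setminus Z$.

\emph{Step 1: the constants.} Choose an integer $\ell$ with $1/3\leq\ell c/2\leq2/5$. Choose $\varepsilon_1$ small in terms of $q$. Take $N$ and $\varepsilon_2$ from Proposition~\ref{absorber}, with $\varepsilon_2$ also small in terms of $q$. Put $I_k=(kc/2,\,1-kc/2)$.

Say that a ring $P$ \emph{serves} a compact set of radii if each radius $\varrho$ in the set has an angle $\theta$ such that both $|\varrho e^{i\theta}-c|$ and $|\varrho e^{i\theta}-2c|$ lie in $P$. By compactness this then holds, with a uniform margin, for a proportion of the angles that is bounded below.

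We choose rings $P_\ell,P_{\ell-1},\dots,P_2$ in this order, with disjoint closures, such that $\overline P_k\subseteq I_k$ and $P_k$ serves $\overline I_{k-1}$. We keep them at distance at least $c/C_1$ from $c$, $2c$ and $3c$, where $C_1$ is a large absolute constant. Each ring can have arbitrarily small width. Indeed, take $\theta$ within $1/2$ of $\pi$ if $\varrho\leq1/2$, and within $1/2$ of $0$ otherwise. Then both moduli lie in $I_k$. By Lemma~\ref{samples}(1), they avoid the closed set of forbidden radii for a nonempty open set of angles. They are nonconstant analytic functions of $\theta$, so for some of these angles both lie in any given dense open set of small measure. Compactness reduces this open set to a ring.

Next choose $\varrho_1$ very small and put $\varrho_0=C_1\varrho_1$. Let $P_0$ be the $\varrho_1$-neighbourhood of $\{c,2c,3c\}$. The same argument gives a ring $P_1$ of width less than $\varrho_1$ that serves $[\varrho_0,1]$, with $\overline P_1\subseteq I_1$ disjoint from the closures of the other rings.

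Let $\Omega=\bigcup_{k=0}^\ell P_k$. We make its width less than $\varepsilon_2$. We also make the width of $P_{k-1}$, and that of $P_0\cup P_1$ when $k=2$, so small that Lemma~\ref{samples}(1) gives the sparsity that Lemma~\ref{cover} requires for covering it from $P_k$. For $k=\ell$ we use the last form of that lemma.

Put $X=(\varrho_0,1)\setminus\overline\Omega$. Let $\varepsilon$ be much smaller than Lemma~\ref{cover} requires for $P_1$. Choose a continuous radial function $\chi\colon\CC\to[0,1]$, compactly supported in $X$, that equals $1$ on $X$ outside a ring of very small width. Finally choose $\delta_0$ small, and then $n$ large. Let $W$ be given by Proposition~\ref{absorber} for $P=P_\ell$.

\emph{Step 2: a fractional packing.} Let $a(\varrho)$ be the average over $\theta$ of $\chi(\varrho e^{i\theta}+c)$. By Lemma~\ref{samples}(1), we have $a\geq1/4$ on $[\varrho_0,1]$. Hence the equation
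\[r\,a(\varrho)F_0(\varrho)+\frac1{2\pi}\int_0^{2\pi}(\chi F_0)(|\varrho e^{i\theta}-c|)\,d\theta=1\]
has a continuous solution on $[\varrho_0,1]$ with $1/(2r)\leq F_0\leq5/r$. Extend $F_0$ to a continuous radial function on $\CC$ with the same bounds.

Let $\psi\colon\CC\to[0,1]$ be a continuous $\tG$-invariant function that vanishes near $\overline W$ and equals $1$ outside a very small neighbourhood of it. Put $\chi_0(x)=\chi(x)$, and $\chi_i(x)=\chi(x+c)$ for $i\geq1$. Define
\[L'F(v)=\frac1n\sum_{i=0}^r\ \sum_{x\in\phi_i^{-1}(Gv)}F(x)\chi_i(x)\prod_{0\leq j\leq r,\ j\neq i}\psi(\phi_jx).\]
Without the factors $\psi$, the function $L'F_0$ would be within $\varepsilon$ of $1$ for $\varrho_0\leq|v|\leq1$. These factors change it by a continuous function supported in $J$, of norm $O(\varepsilon_1)$.

The operator $L'Q$ acts on the continuous $\tG$-invariant functions supported in $J$. By Lemma~\ref{inverse}, Proposition~\ref{absorber}(2) and Lemma~\ref{samples}(1), it is within $O(\varepsilon_1+\sqrt{\varepsilon_2})$ of the identity, and so is invertible. The implied constants depend only on $q$. We can therefore correct $F_0$ by $O(\varepsilon_1)$ to a positive $\sigma$-invariant function $F$ with $|L'F-1|\leq\varepsilon$ for $\varrho_0\leq|v|\leq1$. Then
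\[w(x)=F(x)\chi(x)\chi(x+c)\prod_{j=0}^r\psi(\phi_jx)\]
satisfies $|Lw-\chi\psi|\leq2\varepsilon$.

Multiply $w$ by $1-2\varepsilon$, and by a $\sigma$-invariant cutoff that vanishes near the non-regular points. The radii in $X$ stay away from all the numbers $|t_i-t_j|$, which are close to $0$, $c$ or $2c$. So by Lemma~\ref{samples}(2), a sharp enough cutoff changes $Lw$ by only $O(1/n)$ outside a very small neighbourhood of the mirrors.

Apply Proposition~\ref{nibble}. It gives a packing that covers a $\tG$-invariant open subset of $X\setminus W$. Let $Y_1$ consist of the uncovered points of $\overline X\setminus W$ and all mirror points with modulus in $[\varrho_0,1]\setminus P_0$. This set is compact. For $z\in\overline P_1$, the sample $S_{i0}(z)$ has $O(\varepsilon n)$ points in $Y_1$, with an absolute implied constant.

\emph{Step 3: the exceptional points.} Let $O$ be an open disc about $0$ of radius $\varepsilon_0$, very small in terms of $n$, and put
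\[O'=\{z\in O\setminus Z\mid-\pi/n<\arg z\leq\pi/n\}.\]
Add the sets $O'-c$, $c-(O\setminus O')$ and $O-3c$ to the packing. By Lemma~\ref{general} this is allowed. It covers $O\setminus Z$, the orbits of the discs of radius $\varepsilon_0$ about $-2c$ and about the points $\phi_i(-c)$ and $\phi_i(-3c)$ with $1\leq i\leq r$, and the set $G(2c-(O\setminus O'))$.

For each orbit $\tG s_i$ that is not yet covered, choose a plain index $k$ with $|c+t_k|\neq|s_i|$, and consider the tiles $x=\phi_k^{-1}(gs_i)$. For a positive proportion of the letters $g$, the points $\phi_0(x),\dots,\phi_r(x)$ lie in $P_0$. By Lemmas~\ref{samples} and~\ref{general}, only $O(1)$ letters put one of them on a mirror or on $\Gamma$. Only $O(1)$ letters give two of them the same modulus, or give one other than $gs_i$ the modulus of an $s_j$ or of the centre of an earlier disc. Choose one of the remaining letters, and add the discs of radius $\varepsilon_0$ about $x$ and $\bar x$. If $\varepsilon_0$ is small, all the discs covered in this step, apart from $O$, lie in $P_0\setminus\Gamma$.

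\emph{Step 4: covering down.} First apply Lemma~\ref{cover} with $Y=\{\varepsilon_0\leq|v|\leq\varrho_0\}$ and $P=P_0$, to cover the points of $Y\setminus Z$ with $|v|<\varrho_0$. The letters with $|\operatorname{Re}gv|<\varrho_1/2$ have all their targets in $P_0$, and their proportion is bounded below by an absolute constant. The samples $S_{i0}(z)$ have a proportion $O(\varrho_0/c)$ in $Y$, which is small.

We discard the letters for which a target lies on a mirror or on $\Gamma$, or two targets have the same modulus. By Lemma~\ref{samples} there are $O(1)$ of these. The $i$th target is at distance $|v|\geq\varepsilon_0$ from $\phi_i(-c)$, so it avoids the open disc about that point. Avoiding the closures of the other discs of Step~3 costs $O(1)$ further letters, provided $\varepsilon_0$ is small enough.

Next apply Lemma~\ref{cover} with $Y=Y_1$, $Y'=Y_1\cap D$ and $P=P_1$. Then, for $k=2,\dots,\ell$ in turn, apply it with $P=P_k$ to the uncovered part of $P_{k-1}$. For $k=2$ we include the uncovered part of $P_0\setminus Z$, and take $Y$ to be $\overline P_0\cup\overline P_1$ less the open discs covered in Step~3 about the orbits of the $s_i$ and of $-2c$.

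In all these applications the ring $P$ serves the radii of $Y$, and $Y$ misses the orbits of the $s_i$ and of $-2c$. So only $O(1)$ letters put a target on a mirror, and there are enough good pairs. For $k=\ell$ we use the last assertion of the lemma.

The part of $D\setminus Z$ that is still uncovered is $W\cup Y$ with $Y\subseteq P_\ell$. The set $Y$ misses the mirrors, and each fibre has lost at most one point. Every asymmetry under $\sigma$ started on a mirror or in $Z\cup\sigma Z$ and has been moved by at most $\ell$ switches. Thus $Y$ is admissible, and Proposition~\ref{absorber} completes the packing.
\end{proof}

\end{document}
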